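\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ds}{\mathcal D^{s,2}}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dxi}{\,\mathrm d\xi}

\title[Uniqueness for fractional Schr\"odinger equations]{On fractional Schr\"odinger equations with Hardy potentials: uniqueness of positive solutions and localization of binding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the equation $(-\Delta)^su-\lambda|x|^{-2s}u+\omega u=u^p$ has exactly one positive solution of finite energy, both in $\R^N$ (with $\omega>0$, and up to translations if $\lambda=0$) and in a ball (with $\omega\ge0$). This holds for all $N\ge2$, all $s\in(0,1)$, all subcritical $p>1$ and all $\lambda\ge0$ below the Hardy constant, with no assumption on the energy level or on the Morse index. The case $\lambda=0$ gives the fractional analogues of the uniqueness theorems of Kwong and of Gidas, Ni and Nirenberg. The proof rests on a nonlocal shooting method, in which the value at the origin is prescribed and the value at infinity is left free. As an application, we obtain a nonlinear localization of binding for multipolar Hardy potentials.
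\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $s\in(0,1)$ and $N\ge2$. Given real masses $\lambda_1,\dots,\lambda_k$ and distinct poles $a_1,\dots,a_k\in\R^N$, consider the fractional Schr\"odinger operator
\begin{equation}\label{eq:operator}
\mathcal L_{\lambda_1,\dots,\lambda_k,a_1,\dots,a_k}:=(-\Delta)^s-\sum_{i=1}^k\frac{\lambda_i}{|x-a_i|^{2s}} .
\end{equation}
The fractional Laplacian has symbol $|\xi|^{2s}$ and bilinear form
\[
(u,v)_{\Ds}:=\frac{C(N,s)}2\int_{\R^{2N}}\frac{(u(x)-u(y))(v(x)-v(y))}{|x-y|^{N+2s}}\dx\,\mathrm dy .
\]
Each singular term is controlled by the sharp Hardy inequality of Herbst \cite{Herbst},
\begin{equation}\label{eq:hardy}
\gamma_H\int_{\R^N}\frac{u^2}{|x|^{2s}}\dx\le\|u\|_{\Ds}^2,\qquad
\gamma_H=2^{2s}\frac{\Gamma^2\big(\frac{N+2s}4\big)}{\Gamma^2\big(\frac{N-2s}4\big)} .
\end{equation}

Felli, Mukherjee and Ognibene \cite{FMO} determined the masses for which the poles can be placed so that \eqref{eq:operator} is positive definite. Their tool is localization of binding: singularities that are far apart can be studied separately. Positivity is the starting point for nonlinear equations driven by \eqref{eq:operator}, see \cite{MMO}. To localize such an equation, one must know the positive solutions attached to a single pole. The aim of this paper is to determine them in the subcritical range, where the question has been open even for a pole of zero mass.

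We thus study the problem
\begin{equation}\label{eq:main}
(-\Delta)^su-\frac{\lambda}{|x|^{2s}}\,u+\omega u=u^p\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^N\setminus\Omega,
\end{equation}
under the standing assumptions
\begin{equation}\tag{$H$}\label{eq:H}
\begin{gathered}
0\le\lambda<\gamma_H,\qquad 1<p<\frac{N+2s}{N-2s},\\
\text{either $\Omega=\R^N$ and $\omega>0$,\quad or $\Omega=B_1$ and $\omega\ge0$.}
\end{gathered}
\end{equation}
Let $X$ be the space of functions in $H^s(\R^N)$ that vanish outside $\Omega$, let $X_r$ be its radial subspace, and set
\[
\E(u,v):=(u,v)_{\Ds}+\omega\int_{\R^N}uv\dx,\qquad \E(u):=\E(u,u).
\]
By a \emph{positive solution} of \eqref{eq:main} we mean a weak solution $u\in X$ with $u\ge0$ and $u\not\equiv0$.

For $s=1$ and $\lambda=0$, uniqueness of the positive solution is due to Gidas, Ni and Nirenberg \cite{GNN} when $\omega=0$ and to Kwong \cite{Kwong} when $\omega>0$; see also \cite{McLeod}. In the fractional case with $\lambda=0$, Amick and Toland \cite{AT} treated the Benjamin--Ono equation. Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness in $\R^N$ among \emph{ground states}, that is, among positive solutions of Morse index one. Ground states in the ball are treated in \cite{DP,FW2}, and ground states with a critical Hardy potential in \cite{GWZ}. Whether positive solutions of higher Morse index exist was left undecided. As far as we know, they have been excluded only in dimension one, see \cite{FW1,JZZ}, and in asymptotic regimes of $s$ or $p$, see \cite{DIS,DMIS}.

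The classical proofs use the initial value problem for the radial ODE, which has no direct nonlocal counterpart. For instance, radial solutions of a fractional equation in a ball are not determined by their value at the centre \cite{MOV}. Our substitute is to let the solution tend to a free constant $b$ at infinity. This adds one degree of freedom, and the following lemma shows that the value at the origin removes it.

\begin{lemma}[Uniqueness Criterion]\label{lem:criterion}
Let $V\ge0$ be bounded, radial, nonincreasing and compactly supported. Let $b\in\R$, and let $w$ be a bounded radial function such that $w-b\in X$ and
\begin{equation}\label{eq:linear}
(-\Delta)^sw+\omega(w-b)=Vw\quad\text{weakly in }\Omega .
\end{equation}
Then $w$ is continuous. If $w(0)=0$, then $w\equiv0$ and $b=0$.
\end{lemma}

For $b=0$, $\Omega=\R^N$ and regular $V$, this is a theorem of \cite{FLS}, proved with a monotonicity formula related to the one of Cabr\'e and Sire \cite{CS}. That argument was applied in \cite{CGHMV} to differences of solutions of the plasma equation $(-\Delta)^su=((u-C)^+)^p$, where uniqueness then follows by scaling. We use the same multiplier $w'(r)$, but we work with the Mellin transform and finite differences instead of the extension. Our main result is the following.

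\begin{theorem}\label{thm:main}
Assume \eqref{eq:H}. Then problem \eqref{eq:main} has exactly one positive solution $Q_\lambda$, up to translations in the case $\Omega=\R^N$, $\lambda=0$. It is radial and strictly decreasing in $\Omega$. On $X_r$, the linearized operator
\begin{equation}\label{eq:linearized}
(-\Delta)^s-\lambda|x|^{-2s}+\omega-pQ_\lambda^{p-1}
\end{equation}
has Morse index one and trivial kernel.
\end{theorem}

In particular, the Morse index assumption can be removed from the uniqueness theorem of \cite{FLS}, and the fractional Lane--Emden problem in a ball has a single positive solution. The cases $\lambda<0$, $\lambda=\gamma_H$ and $\omega<0$ are not covered.

Here is the idea of the proof. After truncating the coefficients, we show that for every $a>0$ there are exactly one constant $b(a)$ and one radially decreasing function $u_a$ such that $u_a(0)=a$, $u_a-b(a)\in X$ and
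\[
(-\Delta)^su_a+\omega(u_a-b(a))=F(|x|,u_a),
\]
where $F$ collects the Hardy term and the power. Positive solutions correspond to zeros of the continuous function $b$. Next, Lemma \ref{lem:criterion} implies that the linear operator acting on $u_a-u_{a'}$ is invertible whenever $b(a)\ne b(a')$. So its Morse index cannot change, and it plays the role of the intersection number in the ODE theory. We can then follow the order of Kwong's argument: the solution at the first zero of $b$ has index one, the index stays equal to one while $b\le0$, and therefore $b$ never returns to zero.

Uniqueness is a feature of the one-pole problem. With several distant poles, each of them may or may not carry a copy of its own solution.

\begin{theorem}[Nonlinear Localization of Binding]\label{thm:binding}
Let $\Omega=\R^N$, let $\omega$ and $p$ be as in \eqref{eq:H}, and let $\lambda_1,\dots,\lambda_k\in(0,\gamma_H)$. There exist $\delta,d_0>0$ with the following property. If $\min_{i\ne j}|a_i-a_j|\ge d_0$ and $\emptyset\neq\mathcal I\subseteq\{1,\dots,k\}$, then the equation
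\[
\mathcal L_{\lambda_1,\dots,\lambda_k,a_1,\dots,a_k}u+\omega u=u^p\quad\text{in }\R^N
\]
has exactly one positive solution with $\big\|u-\sum_{i\in\mathcal I}Q_{\lambda_i}(\cdot-a_i)\big\|_{H^s}\le\delta$. These $2^k-1$ solutions are distinct.
\end{theorem}

Section \ref{sec:prelim} introduces the truncated problems and collects preliminary facts. Section \ref{sec:criterion} contains the proof of Lemma \ref{lem:criterion}. In Section \ref{sec:second} we show that the second radial eigenvalue of the linearization cannot vanish when $b\le0$. The shooting argument is carried out in Section \ref{sec:shooting}, and the truncation is removed in Section \ref{sec:proof}. Section \ref{sec:binding} deals with Theorem \ref{thm:binding}. The known results that we use are stated in the Appendix.

\medskip\noindent{\bf Notation.} The following conventions are in force.
\begin{itemize}
\item[-] $B_\rho$ is the open ball of radius $\rho$ centred at $0$, and $R\in\{1,\infty\}$ is the radius of $\Omega$;
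\item[-] $r:=|x|$, and radial functions are identified with functions of $r$;
\item[-] $t^\pm:=\max\{0,\pm t\}$, $\ \sigma:=\frac{N-2s}2$, $\ q:=\frac{p+1}{p-1}$; note that $\sigma(p-1)<2s$;
\item[-] integrals without domain and measure are taken over $\Omega$ with respect to $\mathrm dx$;
\item[-] $H_\ell:=\{x_1>\ell\}$, and $x^\ell$ is the reflection of $x$ in $\partial H_\ell$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Truncated Problems}
By \eqref{eq:hardy} and the Sobolev inequality,
\begin{equation}\label{eq:coercive}
\E(\varphi)-\lambda\int r^{-2s}\varphi^2\ge c\|\varphi\|_{H^s}^2\ge c'\|\varphi\|_{L^{p+1}}^2\quad\text{for all }\varphi\in X.
\end{equation}
Since $N\ge2$, the embedding of $X_r$ in $L^{p+1}$ is compact \cite{Lions}. Let $K$ be the Green operator of $(-\Delta)^s+\omega$ in $\Omega$, see Proposition \ref{A:green}.

If $g\ge0$ is radial, nonincreasing and nontrivial, and $z=Kg\in X$, then \emph{$z$ is radial and strictly decreasing in $\Omega$}. Indeed, for $0<\ell<R$ the function $d=z(x^\ell)-z(x)$ satisfies $(-\Delta)^sd+\omega d\ge0$ in $H_\ell\cap\Omega$ and $d\ge0$ in $H_\ell\setminus\Omega$. It is not identically zero, because $z$ is radial, nontrivial and square integrable. Hence $d>0$ in $H_\ell\cap\Omega$ by Proposition \ref{A:odd}.

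We truncate the coefficients of \eqref{eq:main}, and we also allow a small perturbation of the power. The latter will serve in Section \ref{sec:proof} to approximate solutions that might be degenerate. Fix a compact interval $I\subset(0,\infty)$. For a smooth function $h$ supported in $I$, set
\[
f(t):=(t^+)^p+h(t),\qquad \Pi(t):=tf'(t)-f(t).
\]
We always assume $\|h\|_{C^2}\le h_0$. The constant $h_0$ is so small that, on $(0,\infty)$, the functions $f,f',f''$ lie between one half and twice their values for $h=0$. Thus $f$ is convex and $\Pi'(t)=tf''(t)>0$ for $t>0$. For $\eps\in(0,1)$ let $\chi$ be the indicator function of $\{r<1/\eps\}$, and set
\[
W(r):=\lambda\min\{r^{-2s},\eps^{-2s}\},\qquad F(r,t):=\chi(r)\big(W(r)t^++f(t)\big).
\]
The case $\eps=0$ will always mean $\chi=1$, $W=\lambda r^{-2s}$ and $h=0$. We write $F_t:=\chi\,(W\mathbf 1_{\{t>0\}}+f'(t))$. Both $F$ and $F_t$ are nonnegative, nonincreasing in $r$ and nondecreasing in $t$.

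A \emph{profile of level $b\in\R$} is a radial nonincreasing function $u$ such that $u^+\not\equiv0$, $u-b\in X$ and
\begin{equation}\label{eq:profile}
u=b+K[F(r,u)].
\end{equation}
If $\eps>0$ we require $u$ to be bounded, and if $\eps=0$ we require $b=0$. Profiles are strictly decreasing in $\Omega$. By Proposition \ref{A:green}, they are continuous away from the origin, and everywhere if $\eps>0$.

\subsection{Symmetry and Pointwise Estimates}

\begin{lemma}\label{lem:symmetry}
Let $\eps\in[0,1)$, and let $u\in X\setminus\{0\}$ be a nonnegative weak solution of $(-\Delta)^su+\omega u=F(|x|,u)$ in $\Omega$. Then $u$ is a profile of level $0$, after a translation if $\Omega=\R^N$ and $\lambda=\eps=0$. Moreover $u\in L^1$,
\[
u\le Cr^{-\sigma},\qquad\text{and}\qquad u(0)\le C\eps^{-\sigma}\ \text{ if }\eps>0,
\]
where $C$ depends only on $N,s,p,\lambda,\omega$ and on an upper bound for $\E(u)$.
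\end{lemma}

\begin{proof}
Since $u=K[F(|x|,u)]$, we have $u>0$ in $\Omega$. If $\Omega=\R^N$ and $\lambda=\eps=0$, the symmetry is proved in \cite[Proposition 3.1]{FLS}. In the other cases we move planes. For $0<\ell<R$ let $d_\ell:=u(x^\ell)-u(x)$ and $v_\ell:=d_\ell^-\mathbf 1_{H_\ell}\in X$. By Proposition \ref{A:odd} and the monotonicity of $F$,
\[
\E(v_\ell)\le\int\big(F(|x|,u(x))-F(|x^\ell|,u(x^\ell))\big)v_\ell\le\int\big(\lambda r^{-2s}+Cu^{p-1}\big)v_\ell^2 .
\]
By \eqref{eq:coercive}, either $v_\ell=0$ or $\int_{\{v_\ell>0\}}u^{p+1}\ge c>0$. So $v_\ell=0$ for $\ell$ close to $R$. Let $(\ell_0,R)$ be the largest interval on which $v_\ell=0$, and suppose $\ell_0>0$. We cannot have $d_{\ell_0}\equiv0$: in the ball because $u>0$, and in $\R^N$ because $F$ depends on $r$. Hence $d_{\ell_0}>0$ in $H_{\ell_0}\cap\Omega$ by Proposition \ref{A:odd}. Then $\int_{\{v_\ell>0\}}u^{p+1}\to0$ as $\ell\to\ell_0$, which contradicts the choice of $\ell_0$. Thus $\ell_0=0$ for every direction, and $u$ is radial and nonincreasing.

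Monotonicity and the bound in $L^{2N/(N-2s)}$ give $u\le Cr^{-\sigma}$. In $\R^N$, the potential $F(r,u)/u$ is at most $\omega/2$ outside a ball, $F(r,u)$ is locally integrable, and $K$ has norm $1/\omega$ on $L^1$ and on $L^2$. A Neumann series then gives $u\in L^1$.

Let $\eps>0$ and $\delta:=2s-\sigma(p-1)>0$. We have $F(r,u)\le(\lambda\eps^{-2s}+Cr^{\delta-2s})u$. By the bound on the kernel of $K$, each use of \eqref{eq:profile} lowers the order of the singularity of $u$ by a fixed amount, so $u$ is bounded. Also $F(r,u)\le Cr^{-2s-\sigma}$ for $r\le1$ and $F(r,u)\le C$ for $r\ge1$. Splitting \eqref{eq:profile} at the radii $\eta\eps$ and $1$, with $\eta\in(0,1)$, we get
\[
u(0)\le C(\eta^{2s}+\eta^\delta)\,u(0)+C(\eta\eps)^{-\sigma}.
\]
It remains to choose $\eta$ small.
\end{proof}

\subsection{Radial Eigenvalues}
Let $\mathcal V$ be the class of radial nonincreasing potentials $V\ge0$ such that $V\le\lambda r^{-2s}+V_1$ for some $V_1\in L^q$. For $V\in\mathcal V$ set $L_V:=(-\Delta)^s+\omega-V$ and
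\[
\mu_j(V):=\inf_{\substack{S\subset X_r\\ \dim S=j}}\ \max_{\varphi\in S\setminus\{0\}}\frac{\E(\varphi)-\int V\varphi^2}{\E(\varphi)} .
\]
These are higher analogues of the quantity $\mu(V)$ of \cite{FMO}. By H\"older's inequality,
\begin{equation}\label{eq:lip}
|\mu_j(V)-\mu_j(\widetilde V)|\le C\|V-\widetilde V\|_{L^q(\Omega)} .
\end{equation}
The $\mu_j(V)$ are the min-max values of $1-KV$ on $X_r$, whose essential spectrum lies in $[1-\lambda/\gamma_H,1]$. Hence the kernel $\ker L_V$, which we always take in $X_r$, is nontrivial if and only if some $\mu_j(V)$ vanishes. By the Perron--Frobenius argument,
\begin{equation}\label{eq:PF}
\ker L_V\text{ contains a nontrivial }\phi\ge0\quad\Longrightarrow\quad\mu_1(V)=0<\mu_2(V).
\end{equation}

\begin{lemma}\label{lem:oscillation}
Let $V\in\mathcal V$ and $\mu_2(V)=0$. Then there are $\phi\in\ker L_V$ and $r_*\in(0,R)$ such that $\phi\ge0$ for $r<r_*$, $\phi\le0$ for $r>r_*$, and $\phi^\pm\not\equiv0$.
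\end{lemma}

\begin{proof}
Choose Lipschitz, compactly supported, radial nonincreasing functions $V_n$ with $0\le V_n\le V$ and $V_n\to V$ a.e. Let $U_n:=0$ if $\Omega=\R^N$, and $U_n:=\min\{n,n^2(r-1)^+\}$ if $\Omega=B_1$. Let $E_1^n\le E_2^n$ be the first radial min-max values of $(-\Delta)^s+\omega-V_n+U_n$ on $L^2(\R^N)$. The form of $L_V$ is nonpositive on some two-dimensional subspace of $X_r$, so $\limsup E_2^n\le0$. Thus, for large $n$, both values lie below the essential spectrum. Orthonormal eigenfunctions $\phi_1^n,\phi_2^n$ are bounded in $H^s$, by \eqref{eq:hardy} and interpolation. We pass to weakly convergent subsequences and call $\phi$ the limit of $\phi_2^n$.

In $\R^N$ we have $E_2^n\ge0$, since $V_n\le V$. So $E_2^n\to0$, and \eqref{eq:coercive} gives $\int V_1(\phi_2^n)^2\ge c>0$ for large $n$. Hence $\phi\not\equiv0$. In the ball, $\int_{\R^N}U_n(\phi_j^n)^2\dx$ is bounded. Hence $\phi_1^n,\phi_2^n$ converge in $L^2$ to orthonormal eigenfunctions of $L_V$ in $X_r$, and $\mu_2(V)=0$ forces $E_2^n\to0$. In both cases $\phi\in\ker L_V\setminus\{0\}$. By Proposition \ref{A:FLS}, $\phi$ changes sign at most once, and by \eqref{eq:PF} it does change sign.
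\end{proof}

\begin{lemma}\label{lem:first}
Let $u$ be a profile of level $b\le0$. Then $V:=F_t(r,u)$ belongs to $\mathcal V$ and $\mu_1(V)<0$. Moreover $\|u^+\|_{L^{p+1}}\ge c_0$ and $\sup u\ge c_0$, with $c_0>0$ independent of $u$, $\eps$ and $h$.
\end{lemma}

\begin{proof}
Since $b\le0$, we have $u^+\in X_r$, so $V\in\mathcal V$. Moreover
\[
\E(u^+)\le\E(u-b,u^+)=\int F(r,u)u^+<\int V(u^+)^2 .
\]
Hence $\mu_1(V)<0$. By \eqref{eq:coercive} we also get $c\|u^+\|_{H^s}^2\le2\int(u^+)^{p+1}$, which gives both lower bounds.
\end{proof}

\section{A uniqueness criterion for monotone potentials}\label{sec:criterion}

Recall that $(-\Delta)^sr^{\alpha-\sigma}=\Lambda(\alpha)r^{\alpha-\sigma-2s}$ for $r>0$, where
\[
\Lambda(\alpha)=2^{2s}\frac{\Gamma\big(\frac{N+2s+2\alpha}4\big)\Gamma\big(\frac{N+2s-2\alpha}4\big)}{\Gamma\big(\frac{N-2s+2\alpha}4\big)\Gamma\big(\frac{N-2s-2\alpha}4\big)},
\]
see \cite{FLiS} and \cite[Section 2]{FMO}. By analytic continuation this holds for all complex $\alpha$ with $|\operatorname{Re}\alpha|<\frac{N+2s}2$. We use it on the line $\operatorname{Re}\alpha=N/2$, where it reads
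\begin{equation}\label{eq:mellin}
(-\Delta)^sr^{s+i\xi}=m(\xi)\,r^{-s+i\xi},\qquad m(\xi):=\Lambda\big(\tfrac N2+i\xi\big),\quad\xi\in\R.
\end{equation}
By Stirling's formula,
\begin{equation}\label{eq:stirling}
m(\xi)=|\xi|^{2s}\big(1+O(|\xi|^{-1})\big)\quad\text{as }|\xi|\to\infty .
\end{equation}

\begin{lemma}\label{lem:symbol}
For every $\xi\in\R$ we have $\operatorname{Re}\big[(s-i\xi)m(\xi)\big]<0$.
\end{lemma}

\begin{proof}
We may assume $\xi\ge0$. Set $G_n:=\Gamma\big(\frac{n+s+i\xi}2\big)/\Gamma\big(\frac{n-s+i\xi}2\big)$ for $n\ge2$. The relation $\Gamma(z+1)=z\Gamma(z)$ gives
\[
-(s-i\xi)m(\xi)=2^{2s}(s+i\xi)\,G_N\overline{G_2}.
\]
From the series for $\Gamma'/\Gamma$, an argument of $G_n$ is
\[
\vartheta_n=\sum_{j\ge0}\int_{n+2j-s}^{n+2j+s}\frac{\xi}{\rho^2+\xi^2}\,\mathrm d\rho .
\]
The intervals are disjoint subsets of $(1,\infty)$, so $0\le\vartheta_N\le\vartheta_2<\pi/2$. Therefore $\arctan(\xi/s)+\vartheta_N-\vartheta_2$ lies in $(-\pi/2,\pi/2)$.
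\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:criterion}]
Let $\zeta:=w-b=K[Vw]$. By Proposition \ref{A:green}, $\zeta$ is uniformly continuous, so it tends to $0$ at infinity. Near the origin, $w$ is of class $C^{0,\gamma}$ for some $\gamma\in(s,1)$. Assume $w(0)=0$. We regard $w,\zeta,V$ as functions of $t=\log r$ and set $y(t):=e^{-st}w(t)$.

By scaling, the norm of $y$ in $H^s(t,t+2)$ is $O(e^{(\gamma-s)t})$ as $t\to-\infty$. It is $O(e^{-st})$ as $t\to+\infty$, because $w$ is bounded and $\zeta\in H^s(\R^N)$. Hence $y\in H^s(\R)$. Also $e^{st}(Vw-\omega\zeta)\in L^2(\R)$.

Let $\eta\in C_c^\infty(-\infty,\log R)$ and $\varphi:=r^{s-N}\eta(\log r)$. We have
\[
(\zeta,\varphi)_{\Ds}=\int_{\R^N}w\,(-\Delta)^s\varphi\dx=|\mathbb S^{N-1}|\int_\R m\,\hat y\,\overline{\hat\eta}\dxi .
\]
The second equality follows from \eqref{eq:mellin} when $y\in C_c^\infty(\R)$. It extends to $y\in L^2(\R)$ because $|(-\Delta)^s\varphi|\le C(1+r)^{-N-2s}$. So \eqref{eq:linear} gives
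\begin{equation}\label{eq:weak}
\int_\R m\,\hat y\,\overline{\hat\eta}\dxi=\int_\R e^{st}(Vw-\omega\zeta)\,\eta\dt .
\end{equation}
By density, this holds for all $\eta\in H^s(\R)$ that vanish for $t\ge\log R$.

For $\delta\in(0,1)$ write $w_\delta:=w(\cdot+\delta)$ and $\zeta_\delta:=\zeta(\cdot+\delta)$. Since $w$ is constant for $t\ge\log R$, we may take
\[
\eta=e^{-st}(w_\delta-w),\qquad\hat\eta=\big(e^{\delta(s+i\xi)}-1\big)\hat y .
\]
Let $C_0:=\sup r^{2s}V$. Since $V$ is nonincreasing,
\[
\int_\R Vw(w_\delta-w)\dt=\frac12\int_\R\big(V(t-\delta)-V(t)\big)w^2\dt-\frac12\int_\R V(w_\delta-w)^2\dt\ge-\frac{C_0}2\int_\R\eta^2\dt .
\]
Since $\zeta$ tends to $-b$ at $-\infty$ and to $0$ at $+\infty$,
\[
-\int_\R\zeta(\zeta_\delta-\zeta)\dt\ge-\frac12\int_\R(\zeta_\delta^2-\zeta^2)\dt=\frac{\delta b^2}2\ge0 .
\]
Write $m=m_1+im_2$ and insert these bounds in \eqref{eq:weak}. We obtain $\int_\R n_\delta|\hat y|^2\dxi\ge0$, where
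\[
\delta\,n_\delta(\xi)=m_1(e^{\delta s}-1)+m_2e^{\delta s}\sin\delta\xi+\frac{C_0}2(e^{\delta s}-1)^2+(C_0-m_1)e^{\delta s}(1-\cos\delta\xi).
\]
By \eqref{eq:stirling}, $|m_1|+|\xi m_2|\le C(1+|\xi|)^{2s}$, and the last term is nonpositive for large $|\xi|$. Hence $n_\delta\le C(1+|\xi|)^{2s}$, uniformly in $\delta$. Moreover $n_\delta\to sm_1+\xi m_2$ pointwise as $\delta\to0$. Fatou's lemma yields
\[
\int_\R\operatorname{Re}\big[(s-i\xi)m(\xi)\big]|\hat y|^2\dxi\ge0 .
\]
By Lemma \ref{lem:symbol}, $y=0$. So $w\equiv0$, and then $b=0$.
\end{proof}

\section{The second radial eigenvalue}\label{sec:second}

The next result extends to negative levels the nondegeneracy theorems for ground states of \cite{FLS,FW2}. As in those papers and in \cite{Kwong}, the proof compares an element of the kernel with $u$ and with the dilations of $u$.

\begin{proposition}\label{prop:second}
The constant $h_0=h_0(I,N,s,p,\lambda,\omega)$ can be chosen so that the following holds for all $\eps\in[0,1)$. Let $u$ be a profile of level $b\le0$. If $\eps>0$, assume that
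\begin{equation}\label{eq:height}
\eps^{2s}f'(u(0))<\gamma_H-\lambda .
\end{equation}
Then $\mu_2(F_t(r,u))\ne0$.
\end{proposition}

Throughout this section we argue by contradiction. We set
\[
\beta:=-b\ge0,\qquad z:=u+\beta\in X_r,\qquad V:=F_t(r,u),\qquad P:=uV-F(r,u)=\chi\,\Pi(u),
\]
and we assume $\mu_2(V)=0$. Let $\phi$ and $r_*$ be given by Lemma \ref{lem:oscillation}. A subscript $*$ denotes the value of a function at $r_*$.

If $\eps>0$, then $V$ is bounded, and so is $\phi$ by Proposition \ref{A:kato}. If $\eps=0$, then $V\le C(1+r^{-2s})$ by Lemma \ref{lem:symmetry}. Applying Proposition \ref{A:kato} to $\rho^\sigma\phi(\rho\,\cdot)$, for $0<\rho\le1$, we find
\begin{equation}\label{eq:phibound}
|\phi|\le C(1+r^{-\sigma}).
\end{equation}
Next, $\E(\phi^\pm)\le\int V(\phi^\pm)^2$. For $\phi^-$ this shows that $V$ does not vanish on the whole of $\{r_*<r<R\}$. For $\phi^+$ it shows that $r_*>\eps$, since $V<\gamma_Hr^{-2s}$ in $B_\eps$ by \eqref{eq:height}. Thus
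\begin{equation}\label{eq:rstar}
r_*>\eps,\qquad\eps r_*<1,\qquad u_*>0 .
\end{equation}

Let $\kappa$ be the positive nondecreasing function defined in \eqref{eq:kappa}. If $\eps>0$ or $\Omega=B_1$, then $V\phi\in L^1$, and the relations $\phi=K[V\phi]$ and $K\kappa=1$ give
\begin{equation}\label{eq:id0}
\int\kappa\phi=\int V\phi .
\end{equation}
This covers all cases with $\beta>0$. Since $\int F(r,u)\phi=\E(z,\phi)=\int Vz\phi$, we always have
\begin{equation}\label{eq:id1}
\int(P+\beta\kappa)\phi=0 .
\end{equation}

Finally, let $g:=F(r,u)-\omega z$, which vanishes outside $\Omega$. By Proposition \ref{A:kato}, $\nu:=g-(-\Delta)^sz$ is a nonnegative measure on $\R^N$, supported in $\R^N\setminus\Omega$. For $\tau>1$, a subscript $\tau$ denotes composition with the dilation $x\mapsto\tau x$.

\begin{lemma}\label{lem:dilation}
For $\psi=\phi$ and for $\psi=-\phi^-$,
\begin{equation}\label{eq:id2}
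\int\big(\chi f(u)-\omega z\big)\psi\le\liminf_{\tau\to1^+}\frac{\langle\nu_\tau,\psi\rangle}{2s(\tau-1)}\le0 .
\end{equation}
\end{lemma}

\begin{proof}
The second inequality holds because $\psi\le0$ for $r>r_*$. By Proposition \ref{A:kato}, $L_V\psi\ge0$ in $\Omega$. We test this with $z-z_\tau$, which is a nonnegative element of $X$, and use $(-\Delta)^sz_\tau=\tau^{2s}(g_\tau-\nu_\tau)$. This gives
\begin{equation}\label{eq:finite}
\int\big[\tau^{2s}g_\tau-g-(V-\omega)(z_\tau-z)\big]\psi\le\tau^{2s}\langle\nu_\tau,\psi\rangle .
\end{equation}
The bracket equals
\[
(\tau^{2s}-1)\big(\chi f(u_\tau)-\omega z_\tau\big)+\chi(\tau^{2s}W_\tau-W)u_\tau^+-\tau^{2s}(\chi-\chi_\tau)\big(W_\tau u_\tau^++f(u_\tau)\big)+\mathcal R,
\]
where $\mathcal R:=F(r,u_\tau)-F(r,u)-V(u_\tau-u)$. The second term is nonnegative and supported in $\overline{B_\eps}$. The third, with its sign, is nonpositive and supported in $\{1/\tau\le\eps r\le1\}$. By \eqref{eq:rstar}, the product of each of them with $\psi$ is nonnegative when $\tau$ is close to $1$. So they can be dropped from \eqref{eq:finite}.

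It remains to show that $\int\mathcal R|\phi|=o(\tau-1)$. By convexity,
\[
0\le\mathcal R\le\chi Wu_\tau^-\mathbf 1_{\{u>0\}}+\chi\big(f'(u)-f'(u_\tau)\big)(z-z_\tau).
\]
The first summand is zero if $\beta=0$. If $\beta>0$, then $\eps>0$, and this summand tends to zero uniformly and is supported in a shell of width $O(\tau-1)$.

For the second summand, consider the shells $S_\rho:=B_{2\rho}\setminus B_\rho$ with $\rho\in2^{\mathbb Z}$. By monotonicity, $\int_{S_\rho}(z-z_\tau)\dx\le C(\tau-1)\rho^Nz(\rho)$. Also $f'(u_\tau)\to f'(u)$ uniformly on $S_\rho$. So the contribution of $S_\rho$, divided by $\tau-1$, tends to zero and is bounded by
\[
C\rho^N\chi(\rho)f'(u(\rho))\,z(\rho)\sup_{S_\rho}|\phi| .
\]
These bounds are clearly summable if $\eps>0$. If $\eps=0$, Lemma \ref{lem:symmetry} and \eqref{eq:phibound} show that they are at most $C\rho^{N-\sigma(p+1)}$ for $\rho\le1$ and $C\rho^Nu(\rho)$ for $\rho\ge1$. They are again summable, because $\sigma(p+1)<N$ and $u\in L^1$. We conclude by dominated convergence.
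\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
\emph{Case 1: $\omega>0$.} For $h=0$, the function $(f(t)-\omega t)/\Pi(t)$ equals $(1-\omega t^{1-p})/(p-1)$, which has positive derivative on $(0,\infty)$. We choose $h_0$ so that the derivative stays positive for $\|h\|_{C^2}\le h_0$.

By \eqref{eq:id2} with $\psi=-\phi^-$, we have $\chi f(u)\ge\omega z>0$ at some radius in $(r_*,R)$. Since $f(t)/(t+\beta)$ is increasing for $t>0$, it follows that
\[
\theta:=\frac{f(u_*)-\omega z_*}{P_*+\beta\kappa_*}\ge0 .
\]
The function $\Psi:=\chi f(u)-\omega z-\theta(P+\beta\kappa)$ vanishes at $r_*$. By \eqref{eq:id1} and \eqref{eq:id2}, $\int\Psi\phi\le0$. On the ball $\{P>0\}$, which contains the sphere $\{r=r_*\}$, the quotient
\[
\frac\Psi P=\frac{f(u)-\omega u}{\Pi(u)}-\theta-\frac{\beta(\omega+\theta\kappa)}{\Pi(u)}
\]
is strictly decreasing in $r$. In the rest of $\Omega$ we have $\Psi\le-\omega z<0$. So $\Psi>0$ for $r<r_*$ and $\Psi<0$ for $r_*<r<R$. Hence $\int\Psi\phi>0$, a contradiction.

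\smallskip
\emph{Case 2: $\omega=0$.} Now $\Omega=B_1$ and $\chi=1$ in $\Omega$. The strict inequality has to come from the boundary term. In what follows, $c$ and $C$ do not depend on $u$, $\phi$, $\eps$ or $h$, and we write $F$ for $F(r,u)$. Let $J:=-\int\kappa\phi$ and
\[
D:=P-P_*\frac{\kappa}{\kappa_*}=(P-P_*)+P_*\Big(1-\frac\kappa{\kappa_*}\Big).
\]
Both summands have the sign of $r_*-r$. By \eqref{eq:id1},
\begin{equation}\label{eq:J}
\int|D||\phi|=\int D\phi=\Big(\beta+\frac{P_*}{\kappa_*}\Big)J,\qquad\text{so that }J>0 .
\end{equation}

The function $M:=(1-r^2)^{s-1}\ge1$ is increasing. Hence $\int MF\ge\int F$ and, by \eqref{eq:id0}, $\int MV\phi\le M_*\int V\phi\le-J$. Proposition \ref{A:green}(iii) then gives
\[
z\ge c\,(1-r)^s\int F,\qquad\phi\le-cJ(1-r)^s\qquad\text{for $r<1$ close to $1$.}
\]
Outside $\overline{B_1}$, the measure $\nu$ has density $C(N,s)\int_{B_1}z(y)|x-y|^{-N-2s}\,\mathrm dy$. This is at least $c\,(r-1)^{-s}\int F$ for $r>1$ close to $1$. Since $\int_{1/\tau}^1(\tau r-1)^{-s}(1-r)^s\,\mathrm dr\ge c(\tau-1)$, Lemma \ref{lem:dilation} yields
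\begin{equation}\label{eq:boundary}
\int f(u)\phi\le-cJ\int F .
\end{equation}

Write $f=\Pi/(p-1)+h_1$. The function $h_1(t)=(ph(t)-th'(t))/(p-1)$ is supported in $I$, and $\|h_1\|_{C^1}\le C\|h\|_{C^2}$. We have
\[
|h_1(u)-h_1(u_*)|\le C\|h\|_{C^2}\frac{|P-P_*|}{1+P_*},\qquad|h_1(u_*)|\le C\|h\|_{C^2}\frac{P_*}{1+P_*} .
\]
For $u_*\le2\max I$, the first bound holds because $\Pi'\ge c$ on $I$. For larger $u_*$, it holds because $P_*-P\ge c(1+P_*)$ wherever $u\in I$. The second bound holds because $\Pi\ge c$ on $I$. Together they give
\[
\Big|h_1(u)-h_1(u_*)\frac{\kappa}{\kappa_*}\Big|\le C\|h\|_{C^2}\frac{|D|}{1+P_*} .
\]
Using \eqref{eq:J} and $\kappa_*\ge\kappa(0)>0$, we obtain $\big|\int h_1(u)\phi\big|\le C\|h\|_{C^2}(1+\beta)J$. Since $\int P\phi=\beta J$, dividing \eqref{eq:boundary} by $J$ leads to
\[
\frac\beta{p-1}+c\int F\le C\|h\|_{C^2}(1+\beta).
\]
If $h_0$ is small, we conclude that
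\begin{equation}\label{eq:small}
\beta+\int F\le C\|h\|_{C^2} .
\end{equation}

This is already a contradiction if $h=0$. Otherwise $\eps>0$, and Proposition \ref{A:pohozaev} applies to $z$. Let $f_1(t):=\int_0^tf$. With Proposition \ref{A:green}(iii), the Pohozaev identity reads
\[
\int\big(Nf_1(u)-\sigma uf(u)\big)+\int\Big(sW+\frac r2W'\Big)(u^+)^2=\sigma\beta\int F+C\Big(\int MF\Big)^2 .
\]
The second integral on the left is nonnegative. Since $N>\sigma(p+1)$, the first is at least $c\int(u^+)^{p+1}$ when $h_0$ is small. By Lemma \ref{lem:first}, the left-hand side is therefore bounded below by a positive constant. Since $M$ is increasing and integrable and $F$ is nonincreasing, Chebyshev's inequality gives $\int MF\le C\int F$. So, by \eqref{eq:small}, the right-hand side is at most $Ch_0^2$. This is impossible for small $h_0$.
\end{proof}

\section{Shooting from the origin}\label{sec:shooting}

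In this section $\eps\in(0,1)$ and $h$ are fixed, with $\|h\|_{C^2}\le h_0$.

\begin{lemma}\label{lem:curve}
For every $a>0$ there is exactly one profile $u_a$ with $u_a(0)=a$. Let $b(a)$ be its level, and set $u_0:=0$, $b(0):=0$. Then $a\mapsto(u_a,b(a))$ is continuous from $[0,\infty)$ to $L^\infty(\R^N)\times\R$.
\end{lemma}

\begin{proof}
Consider the closed convex set of continuous, radial, nonincreasing functions $u$ on $\overline{B_{1/\eps}}$ with $u(0)=a$. The map
\[
u\mapsto a+K[F(r,u)]-K[F(r,u)](0)
\]
sends this set continuously into itself. Since $0\le F(r,u)\le F(0,a)$, its image is relatively compact by Proposition \ref{A:green}. Schauder's theorem provides a fixed point, which extends to a profile through \eqref{eq:profile}.

Let $u,\tilde u$ be profiles of levels $b,\tilde b$. Their difference solves \eqref{eq:linear}, with constant $b-\tilde b$ and potential
\begin{equation}\label{eq:secant}
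\int_0^1F_t\big(r,\theta u+(1-\theta)\tilde u\big)\,\mathrm d\theta .
\end{equation}
This potential is bounded, nonnegative, nonincreasing and compactly supported. So $u(0)=\tilde u(0)$ implies $u=\tilde u$, by Lemma \ref{lem:criterion}. For bounded $a$, the functions $u_a$ are uniformly bounded and equicontinuous. Continuity in $a>0$ thus follows from uniqueness and \eqref{eq:profile}. Continuity at $a=0$ follows from $F(0,a)\to0$.
\end{proof}

For $a\ge0$ and $a'>0$, let $V_{a,a'}$ be the potential \eqref{eq:secant} built from $u_a$ and $u_{a'}$, and set $\mu_j(a,a'):=\mu_j(V_{a,a'})$. For $0<\theta<1$, the function $\theta u_a+(1-\theta)u_{a'}$ is strictly decreasing in $\Omega$, so it is nonzero a.e.\ in $\Omega$. By dominated convergence and \eqref{eq:lip}, \emph{each $\mu_j(a,a')$ is continuous in $(a,a')$}.

\begin{lemma}\label{lem:kernel}
Let $a,a'>0$ be distinct. Then $b(a)=b(a')$ if and only if $\mu_j(a,a')=0$ for some $j$.
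\end{lemma}

\begin{proof}
Let $w:=u_a-u_{a'}$ and $V:=V_{a,a'}$. If $b(a)=b(a')$, then $w$ is a nonzero element of $\ker L_V$. Conversely, let $\phi\in\ker L_V\setminus\{0\}$. It is bounded by Proposition \ref{A:kato}, and $\phi(0)\ne0$ by Lemma \ref{lem:criterion}. The function $w-\frac{w(0)}{\phi(0)}\phi$ vanishes at the origin and solves \eqref{eq:linear} with constant $b(a)-b(a')$. By Lemma \ref{lem:criterion} again, this constant is zero.
\end{proof}

\begin{theorem}\label{thm:truncated}
There is at most one profile $u$ of level $0$ that satisfies \eqref{eq:height}. If it exists, then $\mu_2(F_t(r,u))>0$.
\end{theorem}

\begin{proof}
Condition \eqref{eq:height} says that $u(0)$ belongs to a certain interval $(0,\bar a)$. Suppose that $b$ vanishes somewhere in this interval. By Lemma \ref{lem:first}, $b(a)>0$ for small $a>0$. So there is a first zero $a_0\in(0,\bar a)$.

The positive function $u_{a_0}$ lies in the kernel of the operator with potential $V_{0,a_0}=F(r,u_{a_0})/u_{a_0}$. By \eqref{eq:PF}, $\mu_2(0,a_0)>0$. For $0<a<a_0$ we have $b(a)\ne b(a_0)$, so $\mu_2(a,a_0)\ne0$ by Lemma \ref{lem:kernel}. By continuity, $\mu_2(a_0,a_0)\ge0$. Proposition \ref{prop:second} improves this to $\mu_2(a_0,a_0)>0$.

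We claim that, if $a^*\in[a_0,\bar a)$ and $b\le0$ on $[a_0,a^*]$, then $b$ is strictly monotone near $a^*$. By Proposition \ref{prop:second}, $\mu_2(a,a)$ does not vanish on $[a_0,a^*]$, so $\mu_2(a^*,a^*)>0$. By Lemma \ref{lem:first}, $\mu_1(a^*,a^*)<0$. Hence no $\mu_j(a,a')$ vanishes for $a,a'$ close to $a^*$. By Lemma \ref{lem:kernel}, the continuous function $b$ is injective near $a^*$, and the claim follows.

Since $b>0$ on $(0,a_0)$, the claim shows that $b$ is strictly decreasing near $a_0$. It also shows that the maximal interval $[a_0,a^*)$ on which $b$ is strictly decreasing cannot end at a point $a^*<\bar a$. Therefore $b<0$ on $(a_0,\bar a)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

For a radial positive solution $u$ of \eqref{eq:main}, we write $V[u]:=\lambda r^{-2s}+pu^{p-1}$.

\begin{lemma}\label{lem:approx}
Let $u$ be a radial positive solution of \eqref{eq:main}. There exist a compact interval $I\subset(0,\infty)$ and, for small $\eps>0$, a smooth function $h^\eps$ supported in $I$ and a profile $u^\eps$ of level $0$ for the data $(\eps,h^\eps)$, such that
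\[
\|h^\eps\|_{C^2}\to0,\qquad u^\eps\to u\ \text{ in }L^{p+1},\qquad\eps^{2s}u^\eps(0)^{p-1}\to0\qquad\text{as }\eps\to0 .
\]
If $\ker L_{V[u]}=\{0\}$, we can take $h^\eps=0$.
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be the radial subspaces of $L^{p+1}(\Omega)$ and $L^{(p+1)/p}(\Omega)$. For $\eps\in[0,1)$ and $g\in Y'$, let $T_\eps g\in X_r$ be the solution of
\[
\big((-\Delta)^s+\omega-\chi W\big)v=\chi g\quad\text{in }\Omega .
\]
By \eqref{eq:coercive}, the operators $T_\eps\colon Y'\to X_r$ are uniformly bounded and preserve nonnegativity. If $\eps_n\to0$ and $g_n\rightharpoonup g$ in $Y'$, then $T_{\eps_n}g_n$ and $T_0g_n$ both converge to $T_0g$, weakly in $X_r$ and hence strongly in $Y$. Therefore $T_\eps\to T_0$ in the norm of operators from $Y'$ to $Y$.

The operator $A:=1-T_0\,pu^{p-1}$ is a compact perturbation of the identity on $Y$, and its kernel is $Z:=\ker L_{V[u]}$. Let $\phi_1,\dots,\phi_d$ be a basis of $Z$. By Lemma \ref{lem:symmetry}, $u$ is continuous and strictly decreasing on $(0,R)$. So no nonzero $\phi\in Z$ satisfies $\int h(u)\phi=0$ for all $h\in C_c^\infty(0,\infty)$. We can thus choose $h_1,\dots,h_d\in C_c^\infty(0,\infty)$ such that the matrix $\big(\int h_j(u)\phi_i\big)$ is invertible. Let $I$ contain their supports. If $T_0g$ belongs to the range of $A$, then $g=L_{V[u]}v$ for some $v\in X_r$, so $\int g\phi_i=0$ for all $i$. Hence the functions $T_0h_j(u)$ span a complement of the range of $A$.

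Let $Y_1$ be a closed complement of $Z$ in $Y$, and define $\Phi_\eps\colon Y_1\times\R^d\to Y$ by
\[
\Phi_\eps(v,t):=u+v-T_\eps\Big[\big((u+v)^+\big)^p+\sum_{j=1}^dt_jh_j(u+v)\Big].
\]
These maps are of class $C^1$, and $\Phi_\eps\to\Phi_0$ in $C^1$ on bounded sets. Moreover $\Phi_0(0,0)=0$, and $D\Phi_0(0,0)$ is an isomorphism. By the contraction principle, $\Phi_\eps$ has a zero $(v^\eps,t^\eps)$ that tends to $(0,0)$.

Set $u^\eps:=u+v^\eps$ and $h^\eps:=\sum_jt_j^\eps h_j$. For small $\eps$, the functions $u^\eps$ are nonnegative, nontrivial and bounded in $X_r$, and they solve the truncated equation. By Lemma \ref{lem:symmetry}, they are profiles of level $0$, and $\eps^{2s}u^\eps(0)^{p-1}\le C\eps^{2s-\sigma(p-1)}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A positive solution is obtained by minimizing $\E(\varphi)-\lambda\int r^{-2s}\varphi^2$ over $\varphi\in X_r$ with $\|\varphi\|_{L^{p+1}}=1$, and taking a suitable multiple of a nonnegative minimizer.

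Let $u$ be any positive solution. By Lemma \ref{lem:symmetry}, we may assume that it is a profile for $\eps=0$. Let $u^\eps$ be given by Lemma \ref{lem:approx}, and let $V^\eps:=F_t(r,u^\eps)$, with $F$ built from $(\eps,h^\eps)$. For small $\eps$, Theorem \ref{thm:truncated} applies and gives $\mu_2(V^\eps)>0$. Moreover $\int V^\eps\varphi^2\to\int V[u]\varphi^2$ for every $\varphi\in X_r$. Hence the form of $L_{V[u]}$ is not negative definite on any two-dimensional subspace of $X_r$, that is, $\mu_2(V[u])\ge0$. Lemma \ref{lem:first} and Proposition \ref{prop:second}, with $\eps=0$, now give
\[
\mu_1(V[u])<0<\mu_2(V[u]).
\]
So every positive solution has radial Morse index one and trivial radial kernel.

Finally, let $u$ and $\tilde u$ be radial positive solutions. Since their kernels are trivial, Lemma \ref{lem:approx} approximates both by profiles of level $0$ of the same truncated problem, the one with $h=0$. These profiles satisfy \eqref{eq:height} for small $\eps$, so they coincide by Theorem \ref{thm:truncated}. Letting $\eps\to0$, we obtain $u=\tilde u$.
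\end{proof}

\section{Localization of Binding}\label{sec:binding}

In this section $\Omega=\R^N$. We first exclude nonradial elements of the kernel. As in the positivity criterion of \cite{FMO}, this is done by exhibiting a positive supersolution.

\begin{lemma}\label{lem:nonradial}
If $0<\lambda<\gamma_H$, then the operator \eqref{eq:linearized} has trivial kernel in $H^s(\R^N)$.
\end{lemma}

\begin{proof}
Write $Q=Q_\lambda$ and $V=V[Q]$. By Theorem \ref{thm:main}, a nonzero element of the kernel is not radial. Subtracting one of its reflections and rotating, we obtain a nonzero element $\phi$ that is odd in $x_1$.

For $\ell>0$, the function $d_\ell:=Q(x^\ell)-Q(x)$ is positive in $H_\ell$. By convexity of the power,
\[
(-\Delta)^sd_\ell+\omega d_\ell\ge U_\ell\,d_\ell\ \text{ in }H_\ell,\qquad U_\ell:=V+\lambda Q\,\frac{|x^\ell|^{-2s}-|x|^{-2s}}{d_\ell} .
\]
On functions that are odd with respect to $\partial H_\ell$, the operator $K$ acts as an operator $K_\ell$ on $H_\ell$ with positive symmetric kernel. Thus $d_\ell\ge K_\ell[U_\ell d_\ell]$, and the Schur test shows that $U_\ell^{1/2}K_\ell U_\ell^{1/2}$ has norm at most $1$ on $L^2(H_\ell)$. Equivalently, $2\int_{H_\ell}U_\ell\varphi^2\dx\le\E(\varphi)$ for all $\varphi\in H^s$ that are odd with respect to $\partial H_\ell$.

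We take $\varphi=\phi(\cdot-\ell e_1)$ and let $\ell\to0$. Since $Q$ is differentiable for a.e.\ $r$, Fatou's lemma gives
\[
\int\Big(V+\frac{2s\lambda Q}{r^{2s+1}|Q'|}\Big)\phi^2\le\E(\phi)=\int V\phi^2,
\]
where the fraction takes values in $(0,+\infty]$. Hence $\phi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binding}]
Let $d:=\min_{i\ne j}|a_i-a_j|$ and $\mathcal A:=\mathcal L_{\lambda_1,\dots,\lambda_k,a_1,\dots,a_k}+\omega$. Choose cut-off functions $\eta_0,\dots,\eta_k$ with $\sum_j\eta_j^2=1$, $|\nabla\eta_j|\le C/d$, and $\eta_i=1$ on $a_i+B_{d/4}$ for $i\ge1$. Expanding the squares, we find
\[
\sum_j\|\eta_j\varphi\|_{\Ds}^2-\|\varphi\|_{\Ds}^2=\frac{C(N,s)}2\int_{\R^{2N}}\frac{\sum_j(\eta_j(x)-\eta_j(y))^2}{|x-y|^{N+2s}}\varphi(x)\varphi(y)\dx\,\mathrm dy\le Cd^{-2s}\|\varphi\|_{L^2}^2 .
\]
Applying \eqref{eq:hardy} to each $\eta_i\varphi$, we get, for large $d$,
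\begin{equation}\label{eq:multi}
\langle\mathcal A\varphi,\varphi\rangle\ge\Big(1-\frac{\max_i\lambda_i}{\gamma_H}\Big)\|\varphi\|_{\Ds}^2+\frac\omega2\|\varphi\|_{L^2}^2 .
\end{equation}

Let $U:=\sum_{i\in\mathcal I}Q_{\lambda_i}(\cdot-a_i)$, and let $\Phi(u):=\mathcal Au-(u^+)^p$, as a map from $H^s$ to $H^{-s}$. As $d\to\infty$, we have $U^p-\sum_{i\in\mathcal I}Q_{\lambda_i}^p(\cdot-a_i)\to0$ in $L^{(p+1)/p}$. Also $\int|x-a_j|^{-2s}Q_{\lambda_i}^2(x-a_i)\to0$ for $j\ne i$, by \eqref{eq:hardy} and density. Hence $\Phi(U)\to0$.

We claim that the symmetric operator $D\Phi(U)=\mathcal A-pU^{p-1}$ has a uniformly bounded inverse for large $d$. Otherwise there are configurations with $d\to\infty$ and functions $\varphi_n$ with $\|\varphi_n\|_{H^s}=1$ and $D\Phi(U_n)\varphi_n\to0$. For $i\in\mathcal I$, every weak limit of $\varphi_n(\cdot+a_i)$ lies in the kernel of \eqref{eq:linearized} with $\lambda=\lambda_i$. It is zero by Lemma \ref{lem:nonradial}. Thus $\int U_n^{p-1}\varphi_n^2\to0$, and \eqref{eq:multi} gives $\varphi_n\to0$ in $H^s$, a contradiction.

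The derivative $D\Phi$ is uniformly continuous on bounded sets, with a modulus that does not depend on the poles. By the contraction principle, for small $\delta$ and large $d$ the map $\Phi$ has exactly one zero $u$ with $\|u-U\|_{H^s}\le\delta$. Testing the equation with $u^-$ and using \eqref{eq:multi}, we find $u\ge0$. For small $\delta$ these solutions are nontrivial, and different sets $\mathcal I$ give different solutions.
\end{proof}

\appendix
\section{}

We state here the known facts used above. For the first proposition we refer to \cite{FLS,Silvestre} in $\R^N$ and to \cite{BGR,RS1} in the ball.

\begin{proposition}\label{A:green}
Let $K$ be the Green operator of $(-\Delta)^s+\omega$ in $\Omega$, with $Kg=0$ outside $\Omega$.
\begin{itemize}
\item[(i)] $K$ has a positive symmetric kernel, bounded by $C|x-y|^{2s-N}$. In $\R^N$ it is the convolution with a radial, strictly decreasing function of integral $1/\omega$. It is bounded from $L^\infty(\Omega)$ to $C^{0,s}(\R^N)$, and it maps $L^\infty(\Omega)$ into $C^{0,\gamma}_{\rm loc}(\Omega)$ for all $\gamma<\min\{2s,1\}$.
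\item[(ii)] We have $K\kappa=1$ in $\Omega$, where
\begin{equation}\label{eq:kappa}
\kappa(x):=\omega+C(N,s)\int_{\R^N\setminus\Omega}|x-y|^{-N-2s}\,\mathrm dy .
\end{equation}
\item[(iii)] Let $\Omega=B_1$ and $\omega=0$. If $g\in L^1(B_1)$ is radial and bounded near $\partial B_1$, then
\[
\lim_{r\to1^-}\frac{Kg(r)}{(1-r)^s}=c_{N,s}\int_{B_1}(1-|x|^2)^{s-1}g\dx,\qquad c_{N,s}>0 .
\]
\end{itemize}
\end{proposition}

The function $\kappa$ is radial and subharmonic in $\Omega$, hence nondecreasing. In the ball with $\omega=0$, statement (ii) says that the Poisson kernel has total mass one; the case $\omega>0$ follows from the resolvent identity. Statement (iii) comes from the explicit Green function $G$ in \cite{BGR}. The quotient $G(x,y)/(1-|x|)^s$ is bounded by $C|x-y|^{s-N}$, and it tends to $c\,(1-|y|^2)^s|e-y|^{-N}$ as $x\to e\in\partial B_1$. The spherical mean of $|e-y|^{-N}$ is $(1-|y|^2)^{-1}$.

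The first part of the next proposition is Kato's inequality, obtained by testing with $\varphi\min\{1,nz^+\}$. The second is the local bound for subsolutions, see \cite[Proposition 2.6]{JLX}.

\begin{proposition}\label{A:kato}
\begin{itemize}
\item[(i)] Let $z\in X$ satisfy $(-\Delta)^sz=g$ weakly in $\Omega$, with $|g|\mathbf 1_\Omega\in H^{-s}(\R^N)$. Then $(z^+,\varphi)_{\Ds}\le\int_{\{z>0\}}g\varphi\dx$ for all nonnegative $\varphi\in H^s(\R^N)$.
\item[(ii)] Let $0\le v\in H^s(\R^N)$ satisfy $(-\Delta)^sv\le Av$ weakly in $x_0+B_{1/2}$, for a constant $A$. Then $v\le C\|v\|_{\Ds}$ in $x_0+B_{1/4}$, with $C$ depending only on $N,s,A$.
\end{itemize}
\end{proposition}

\begin{proposition}[\cite{FJ,JW}]\label{A:odd}
Let $H$ be a half-space, and let $d\in H^s(\R^N)$ be odd with respect to $\partial H$. Then $v:=d^-\mathbf 1_H\in H^s(\R^N)$ and $\E(v)\le-\E(d,v)$. If $d\ge0$ in $H$ and $(-\Delta)^sd+\omega d\ge0$ weakly in an open set $D\subset H$, then either $d\equiv0$ or $d$ is locally bounded away from zero in $D$.
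\end{proposition}

\begin{proposition}[{\cite[Section 2]{FLS}}]\label{A:FLS}
Let $U$ be bounded, Lipschitz, radial and nondecreasing. Suppose that $(-\Delta)^s+U$ has at least two radial eigenvalues in $L^2(\R^N)$ below its essential spectrum. Then the second radial eigenfunction changes sign exactly once in $r\in(0,\infty)$.
\end{proposition}

\begin{proposition}[\cite{RS2}]\label{A:pohozaev}
Let $g$ be locally Lipschitz on $\overline{B_1}\times\R$, and set $G(x,t):=\int_0^tg(x,t')\,\mathrm dt'$. Let $z$ be a bounded weak solution of $(-\Delta)^sz=g(x,z)$ in $B_1$, with $z=0$ outside $B_1$. Then
\[
\int_{B_1}\big(NG(x,z)+x\cdot(\nabla_xG)(x,z)-\sigma zg(x,z)\big)\dx=\frac{\Gamma(1+s)^2}2\int_{\partial B_1}\Big(\frac z{(1-r)^s}\Big)^2\mathrm dS .
\]
\end{proposition}

\end{document}
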